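\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Junctions up to dimension seven]{Classification of minimizing junctions for Allen-Cahn systems up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At infinity, a minimizing solution of the Allen-Cahn system is described by a minimizing partition. For any number of wells and a nonempty open set of surface tensions, we classify these partitions in all dimensions $n\le 7$: each one is the flat junction dual to a simplex. Hence every bounded entire minimizing solution is asymptotic, up to rotations, to a flat junction of at most $n+1$ phases. This is a multiphase version of Simons' theorem, and the bound on the dimension is sharp. Some restriction on the tensions is necessary. For a second open set, with six wells, we construct an entire minimizing solution in $\R^4$ all of whose blow-downs have a curved interface. The proofs rest on estimates that are uniform in the ratios of the surface tensions.
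\end{abstract}

\keywords{Allen-Cahn system, minimizing partition, triple junction, Bernstein problem, De Giorgi conjecture}

\maketitle

\section{Introduction}

We study bounded entire solutions of
\begin{equation}\label{eq:AC}
\Delta u-W_u(u)=0,\qquad u:\R^n\to\R^m,\quad n\ge2,
\end{equation}
that are \emph{minimizing}, meaning that no compactly supported perturbation lowers the energy $\int\big(\frac12|\na u|^2+W(u)\big)\,dx$. We ask whether the interfaces of such a solution become flat at infinity, and how they meet. Our hypotheses are the following, where $\eta\in(0,1)$ is a parameter.

\begin{enumerate}
\item[(H1).] $W\in C^2(\R^m;[0,\infty))$ vanishes exactly at $a_1,\dots,a_N$, each $W_{uu}(a_i)$ is positive definite, and $W_u(u)\cdot u>0$ for $|u|>M_0$.
\item[(H2).] The surface tensions
\[
\sigma_{ij}:=\inf\Big\{\int_0^1\sqrt{2W(\gamma)}\,|\gamma'|\,dt:\ \gamma(0)=a_i,\ \gamma(1)=a_j\Big\},\qquad L_i:=\sigma_{iN},
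\]
satisfy
\[
L_j<\eta L_i\quad\text{and}\quad|\sigma_{ij}-L_i|<\eta L_j\qquad\text{for }1\le i<j<N.
\]
\end{enumerate}
Condition (H2) is open, and it allows the ratios $L_j/L_i$ to be arbitrarily small. For three wells it reads $\sigma_{23}<\eta\sigma_{13}$ and $|\sigma_{12}-\sigma_{13}|<\eta\sigma_{23}$, so the angles of a triple junction are close to $(\pi,\frac\pi2,\frac\pi2)$. For any $N$, an example is $\sigma_{ij}=(\alpha_i^2+\alpha_j^2)^{1/2}$ with $0<\alpha_{i+1}\le\frac\eta2\alpha_i$.

We now describe the sharp interface problem. Let $\sigma$ be a metric on $\{1,\dots,N\}$. A \emph{partition} of an open set $A\subset\R^n$ is a map $v\in \mathrm{BV}_{loc}(A;\{1,\dots,N\})$. Its phases, interfaces and energy are
\[
\Om_i=\{v=i\},\qquad \G_{ij}=\pa^*\Om_i\cap\pa^*\Om_j,\qquad E_0(v,A)=\sum_{i<j}\sigma_{ij}\cH^{n-1}(\G_{ij}\cap A).
\]
It is \emph{minimizing in $A$} if no change in a compact subset of $A$ lowers the energy. We identify $v$ with the map $x\mapsto a_{v(x)}$. A \emph{blow-down} of $u$ is an $L^1_{loc}$ limit of $u(R_s\,\cdot)$ with $R_s\to\infty$. Every blow-down of a bounded minimizing solution is a minimizing partition of $\R^n$.

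Let $I$ be a set of at most $n+1$ phases. A \emph{realization} of $I$ is a family $p=(p_i)_{i\in I}$ of points of $\R^n$ with $|p_i-p_j|=\sigma_{ij}$. Under (H2) with $\eta$ small, realizations exist and are affinely independent (Lemma \ref{lem:simplex}). The \emph{standard junction} $u_I$ is the partition
\begin{equation}\label{eq:standard}
\Om_i=\{x:\ p_i\cdot x<p_j\cdot x\ \text{ for all }j\in I\setminus\{i\}\},\qquad i\in I.
\end{equation}
It is determined up to $O(n)$, and its \emph{spine} is the subspace $\bigcap_{i\in I}\overline{\Om_i}$. For $|I|=1,2,3,4$ it is a constant, a hyperplane, a triple junction and a tetrahedral junction, respectively.

Our main result says that nothing else occurs at infinity.

\begin{theorem}\label{thm:main}
For every $N\ge2$ there is $\eta_0=\eta_0(N)>0$ with the following property. Let $n\le7$ and let $W$ satisfy \textup{(H1)} and \textup{(H2)} with $\eta\le\eta_0$. Then for every bounded minimizing solution $u$ of \eqref{eq:AC} there is a set $I$ of at most $n+1$ phases such that
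\[
\lim_{R\to\infty}\ \inf_{O\in O(n)}\|u(R\,\cdot)-u_I(O\,\cdot)\|_{L^1(B_1)}=0.
\]
\end{theorem}

It follows from a Bernstein theorem for partitions, whose proof also gives regularity up to the junctions.

\begin{theorem}\label{thm:partition}
Let $n\le7$ and let $\sigma$ satisfy \textup{(H2)} with $\eta\le\eta_0(N)$.
\begin{enumerate}
\item Every minimizing partition of $\R^n$ is a translate of a standard junction.
\item A partition that is minimizing in an open set $A\subset\R^n$ has a unique blow-up at every point of $A$, and this blow-up is a standard junction. The unit normal of each $\G_{ij}$ extends to a locally H\"older continuous function on $\overline{\G_{ij}}\cap A$.
\end{enumerate}
\end{theorem}

One might expect flatness to hold for $n\le7$ whatever the tensions are. It does not. We take six wells and change only the contact angles of the weakest interface.
\begin{enumerate}
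\item[(H3).] $N=6$, $\ L_j<\eta L_i$ for $i<j\le5$, $\ |\sigma_{ij}-L_i|<\eta L_j$ for $i<j\le4$, and
\[
\sigma_{i6}-\sigma_{i5}>(1-\eta)\sigma_{56}\ \ (i=1,2),\qquad \sigma_{i5}-\sigma_{i6}>(1-\eta)\sigma_{56}\ \ (i=3,4).
\]
\end{enumerate}
Let $K=(0,\infty)^4$, and let $v_*$ be the partition of $\R^4$ given by
\begin{gather*}
\Om_i=\{y_1,\dots,y_{i-1}>0>y_i\}\quad(i\le4),\\
\Om_5=K\cap\{y_1y_2<y_3y_4\},\qquad \Om_6=K\cap\{y_1y_2>y_3y_4\}.
\end{gather*}
Its last interface is a piece of the cone over the Clifford torus.

\begin{theorem}\label{thm:curved}
For every $\delta>0$ there is $\eta>0$ with the following property. If $W$ satisfies \textup{(H1)} and \textup{(H3)}, then \eqref{eq:AC} has a bounded minimizing solution $u$ on $\R^4$ such that, for every blow-down $v$ of $u$,
\begin{enumerate}
\item $|\{v\neq v_*(O\,\cdot)\}\cap B_1|<\delta$ for some $O\in O(4)$;
\item in some ball, $\G_{56}$ is a nonempty smooth minimal hypersurface whose second fundamental form vanishes nowhere.
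\end{enumerate}
\end{theorem}

\begin{rmk}
Both dimensions are optimal. In $\R^8$ the Simons cone \cite{BDG} between two phases $i,j$ is minimizing for every metric $\sigma$. To see this, apply the coarea formula to $\min\{\sigma_{i\,v(x)},\sigma_{ij}\}$ for a competitor $v$. If $n\le3$, every bounded minimizing solution has a blow-down with flat interfaces, for any $\sigma$. Indeed, the monotonicity formula for partitions produces a conical blow-down, and stationary networks on $\mathbb S^2$ consist of great circle arcs \cite{AA}.
\end{rmk}

\begin{rmk}
Smooth potentials satisfying (H2) or (H3) exist already for $m=2$ (Lemma \ref{lem:potentials}). We assume no symmetry, and neither uniqueness nor nondegeneracy of the heteroclinic connections. On the other hand, $\eta_0$ comes from compactness and is not explicit. We do not treat equal surface tensions, and we do not prove that the rotation in Theorem \ref{thm:main} converges as $R\to\infty$.
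\end{rmk}

For the scalar equation with two wells, Simons' theorem \cite{Simons} shows that nonconstant blow-downs are flat when $n\le7$. This is the starting point of Savin's proof \cite{Savin} of De Giorgi's conjecture for minimizers. In dimension $8$ there are minimizers with curved blow-downs \cite{LWW}.

For systems, junction solutions were first constructed in symmetry classes \cite{BGS,GS}. Alikakos and Geng \cite{AG} and Sandier and Sternberg \cite{SS} obtained planar minimizing triple junctions without symmetry. Geng proved that their blow-down is unique \cite{Geng1} and that they become one-dimensional along each interface \cite{Geng2}. The latter is a planar De Giorgi type theorem for three phases, and it motivated the present work. In the plane there are now also a complete classification for a quartic potential \cite{Geng3} and four-junction solutions for unequal tensions \cite{AFG}.

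To go to higher dimensions one needs a substitute for Simons' theorem. For equal tensions, Taylor \cite{Taylor} classified the minimal cones of $\R^3$. The corresponding problem for $n\ge4$ is recorded as open in \cite{CS}. The standard junctions are minimizing by the paired calibrations of Lawlor and Morgan \cite{LM}. For equal tensions one also knows further examples \cite{Brakke}, the piecewise linear minimal cones of $\R^4$ \cite{Valfells}, and regularity near the triple and tetrahedral cones \cite{Simon,CES}. We know of no earlier classification in a dimension $n\ge4$ for three or more phases whose tensions satisfy the strict triangle inequalities. The closest results concern a single free hypersurface: integrands close to area \cite{ASS}, free boundaries in polyhedra \cite{EL}, and capillary surfaces with contact angle close to $\frac\pi2$ \cite{CEL}. In our problem every wall is itself an unknown interface, bent by all the others.

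The proof of Theorem \ref{thm:partition} has three steps. First we prove density estimates that do not depend on the ratios of the tensions. They are a uniform version of the elimination arguments in \cite{White,Leonardi}. Next we let $\eta\to0$. The strongest interface becomes area minimizing, hence a hyperplane. The second becomes a free boundary minimizer in a half-space, hence flat by reflection, and so on.

This only shows that minimizers are nearly flat. The third step gives exact flatness for fixed $\eta$. We measure the excess over the calibrations of \cite{LM} and normalize it by its supremum over all balls, in the spirit of Simon's proof of the Schauder estimates by scaling \cite{SimonSch}. With this normalization the excess cannot concentrate at the junctions, so we need no information about their structure. The linearized problem splits into one Neumann problem for each level of tension, and its solutions are removed by rotations of very different sizes.

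Under (H3) the weakest interface is pinned to four edges of the orthant $K$. The mechanism is the one known for capillary surfaces in wedges \cite{CF}. The edges form the cone over a skew quadrilateral of the kind used by Lawson \cite{Lawson}, and this forces the curvature. The resulting junction reappears at every smaller scale, which lets us follow it down to the diffuse scale. Inward iterations of this kind were used in the plane in \cite{AG,AFG}.

Section \ref{sec:pre} collects the tools. Theorems \ref{thm:main} and \ref{thm:partition} are proved in Section \ref{sec:flat}, and Theorem \ref{thm:curved} in Section \ref{sec:curved}.

\section{Preliminaries}\label{sec:pre}

Balls are open, and $B_r=B_r(0)$. We write $\cH$ for $\cH^{n-1}$, which is the measure in all integrals over hypersurfaces. The perimeter of $F$ in $A$ is $P(F,A)$, and $\spt F$ is the support of Lebesgue measure restricted to $F$. A set is \emph{present} in $A$ if it meets $A$ in positive measure. We put $J_v=\bigcup\G_{ij}$. On $\G_{ij}$ with $i<j$, the unit normal $\nu$ points from $\Om_i$ into $\Om_j$. Sequences are indexed by $s$, and constants never depend on $s$.

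We use two known results.

\begin{proposition}[\cite{Simons,Giusti,Maggi}]\label{prop:perimeter}
Let $n\le7$. The boundary of a perimeter minimizing set in an open subset of $\R^n$ is a smooth minimal hypersurface. A sequence of such sets has a subsequence converging in $L^1_{loc}$ to a minimizer, and the boundaries converge locally smoothly as graphs. A minimizer in all of $\R^n$ is empty, the whole space, or a half-space.
\end{proposition}

Set $E_\e(u,A)=\int_A\big(\frac\e2|\na u|^2+\frac1\e W(u)\big)\,dx$.

\begin{proposition}[\cite{Baldo}; see \cite{Gazoulis} for the version without mass constraint]\label{prop:gamma}
Assume \textup{(H1)}. Let $B$ be a ball and $\e_s\to0$. If $u_s$ and $E_{\e_s}(u_s,B)$ are uniformly bounded, then a subsequence converges in $L^1(B)$ to a partition $v$, and $E_0(v,B)\le\liminf E_{\e_s}(u_s,B)$. Conversely, every partition $v$ of finite energy in $B$ is the $L^1$ limit of a recovery sequence $w_s$, for which $E_{\e_s}(w_s,B)\to E_0(v,B)$.
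\end{proposition}

Radial truncation at $|u|=M_0$ does not increase $E_\e$, so we may take $|w_s|\le M_0$. The following consequence is standard; see \cite{SS} for the plane.

\begin{lemma}\label{lem:limit}
Let $u_s$ be uniformly bounded and minimizing for $E_{\e_s}$ in $B_R$, where $\e_s\to0$. Then a subsequence converges in $L^1_{loc}$ to a partition that is minimizing in $B_R$.
\end{lemma}

\begin{proof}
Locally $|\na u_s|\le C/\e_s$. Compare $u_s$ with a map that passes linearly from $u_s$ to $a_1$ across a spherical layer of width $\e_s$. This bounds the energy on compact sets, so a subsequence converges to a partition $v$.

Let $v'=v$ outside a compact subset of $B_r$, let $r<r'<R$, and let $w_s$ be a recovery sequence for $v'$ in $B_{r'}$. Divide $B_{r'}\setminus B_r$ into about $(r'-r)/\e_s$ layers of width $\e_s$. Since $\sqrt W$ is locally Lipschitz, linear interpolation from $w_s$ to $u_s$ across a layer $T$ costs at most
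\[
C\Big(E_{\e_s}(u_s,T)+E_{\e_s}(w_s,T)+\e_s^{-1}\int_T|u_s-w_s|^2\Big).
\]
For the cheapest layer this tends to zero. Minimality gives $E_0(v,B_r)\le E_0(v',B_{r'})$. Now let $r'\downarrow r$, with $r$ chosen so that $\cH(J_v\cap\pa B_r)=0$.
\end{proof}

\begin{lemma}\label{lem:simplex}
Assume \textup{(H2)} with $\eta$ small. Take $k+1\le n+1$ phases, relabel them $1,\dots,k+1$ in increasing order, and put $\ell_i=\sigma_{i,k+1}$. These phases have a realization. After a translation, every realization has the form
\[
p_{k+1}=0,\qquad p_i=\ell_ib_i,\qquad |b_i|=1,\qquad b_i\cdot b_j=O(\eta)\quad(i<j\le k).
\]
Moreover $\ell_j/\ell_i=O(\eta)$ and $\sigma_{ij}/\ell_i=1+O(\eta)$ for $i<j$.
\end{lemma}

\begin{proof}
The last two estimates follow directly from (H2), as does $\sigma_{ij}-\ell_i=O(\eta\ell_j)$ for $i<j\le k$. So the required Gram matrix of the $b_i$ has off-diagonal entries $(\ell_i^2+\ell_j^2-\sigma_{ij}^2)/(2\ell_i\ell_j)=O(\eta)$. It is therefore positive definite.
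\end{proof}

\begin{lemma}\label{lem:potentials}
For every $\eta$ there are smooth potentials on $\R^2$ satisfying \textup{(H1)} and \textup{(H2)}, for any $N$, and others satisfying \textup{(H1)} and \textup{(H3)}.
\end{lemma}

\begin{proof}
Let $\lambda>2/\eta$. For (H2), put $t_i=\lambda^{N-i}$ for $i<N$, $t_N=0$, and $\kappa_i=0$. For (H3), put $t_i=\lambda^{5-i}$ for $i\le4$, $t_5=t_6=0$, and $\kappa=(1,1,0,0,1,0)$. The numbers $t_i+|\kappa_i-\kappa_j|$, $i<j$, satisfy the strict inequalities required of $\sigma_{ij}$.

These numbers are the distances between the points $a_i$ in the following planar graph $G$. Take the two rails $[0,t_1/2]\times\{0,1\}$, with a rung at each abscissa $t_i/2$. At $(t_i/2,\kappa_i)$ attach an outward vertical segment of length $t_i/2$, and call its endpoint $a_i$.

As $T\to\infty$, the distances for the weight $1+T\dist(\cdot,G)$ converge to the distances in $G$, because minimizing curves have bounded length and subconverge to curves in $G$. Fix $T$ large and let $\sqrt{2W}$ approximate this weight. Then modify $W$ so that it vanishes quadratically in tiny discs around the $a_i$ and is radially increasing far away. The distances change arbitrarily little.
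\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:partition}}\label{sec:flat}

In the first two subsections $\sigma$ satisfies either (H2) or (H3). We group the phases into \emph{blocks} $V_1,\dots,V_M$. Under (H2), $M=N$ and $V_i=\Om_i$. Under (H3), $M=5$, $V_i=\Om_i$ for $i\le4$, and $V_5=\Om_5\cup\Om_6$. In both cases the hypotheses and the triangle inequality give, for $q<M$ and $i<j$,
\begin{equation}\label{eq:tension}
|\sigma_{ij}-L_i|\le\eta L_q\quad\text{if }i\le q\le j,\qquad\qquad \sigma_{ij}\le2\eta L_q\quad\text{if }q<i.
\end{equation}

\subsection{Uniform density estimates}

\begin{lemma}\label{lem:density}
There are $\eta_1,c,C>0$, depending only on $n$ and $N$, with the following property. If $\eta\le\eta_1$ and $v$ is minimizing in $B_R$, then $\cH(J_v\cap B_R)\le CR^{n-1}$. Moreover, every block $V_h$ that is present in $B_{R/2}$ satisfies $|V_h\cap B_R|\ge cR^n$.
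\end{lemma}

\begin{proof}
Fix $h$. For almost every $r<R$ and for $l\neq h$, put
\[
m_l=\cH(\pa^*V_h\cap\pa^*V_l\cap B_r),\qquad P=\sum_{l\ne h}m_l=P(V_h,B_r),\qquad \alpha=\cH(V_h\cap\pa B_r).
\]
Fix $l\ne h$, let $q=\min\{h,l\}$, and give $V_h\cap B_r$ to the phase $l$. For $\eta\le\frac18$, \eqref{eq:tension} shows that the energy per unit area changes by at most
\begin{itemize}
\item $-(1-3\eta)L_q$ on the interface with $V_l$;
\item $2\eta L_q$ on the interface with $V_i$ for $i<q$;
\item $(1+\eta)L_q$ if $l<h$, and $0$ if $l>h$, on the interface with $V_i$ for $i>q$, $i\ne h,l$;
\item $(1+\eta)L_q$ on $V_h\cap\pa B_r$.
\end{itemize}
Minimality therefore yields
\[
m_l\le2\sum_{i>l,\ i\ne h}m_i+4\eta P+2\alpha .
\]
Downward induction on $l$ gives $P\le3^N(4\eta P+2\alpha)$. For small $\eta$ we obtain
\begin{equation}\label{eq:block}
P(V_h,B_r)\le C\,\cH(V_h\cap\pa B_r).
\end{equation}
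Under (H3) we also give $\Om_6\cap B_r$ to the phase $5$. Since $|\sigma_{i5}-\sigma_{i6}|\le\sigma_{56}$, this shows that $\cH(\G_{56}\cap B_r)\le P(V_5,B_r)+\cH(\pa B_r)$. Letting $r\uparrow R$ proves the area bound.

Let $f(r)=|V_h\cap B_r|$. By \eqref{eq:block} and the isoperimetric inequality, $f^{(n-1)/n}\le Cf'$. If $f(R/2)>0$, integration over $(R/2,R)$ gives $f(R)\ge cR^n$.
\end{proof}

\subsection{The limit $\eta\to0$}

For $0\le k\le n$ and Cartesian coordinates $y$, set
\begin{equation}\label{eq:model}
D_i=\{y_1,\dots,y_{i-1}>0>y_i\}\quad(i\le k),\qquad D_{k+1}=\{y_1,\dots,y_k>0\}.
\end{equation}

\begin{proposition}\label{prop:limit}
Let $n\le7$, $\eta_s\to0$ and $R_s\to\infty$. Let $v^s$ be minimizing in $B_{R_s}$ for tensions $\sigma^s$ that all satisfy \textup{(H2)}, or all satisfy \textup{(H3)}, with parameter $\eta_s$. Then a subsequence converges in $L^1_{loc}(\R^n)$ to a partition $v$, and the following hold.
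\begin{enumerate}
\item[(a)] For some $k\le n$ and some Cartesian coordinates, the blocks of $v$ of positive measure, in increasing order, are $D_1,\dots,D_{k+1}$.
\item[(b)] A compact set disjoint from $\spt V_h$ is disjoint from $\spt V^s_h$ for large $s$.
\item[(c)] $P(V_h^s,B)\to P(V_h,B)$ for every $h$ and every ball $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:density} gives compactness and (b). We may assume that $\sum_s\|v^s-v\|_{L^1(B)}<\infty$ for every ball $B$. Then the traces converge on almost every sphere with a given center.

Let $K_q=V_q\cup\dots\cup V_M$ and $\G_q=\bigcup_{j>q}\G_{qj}$, and similarly for $v^s$. We show by induction that $K_q$ is either empty or an orthant $\{y_1,\dots,y_d>0\}$. This holds for $K_1=\R^n$ with $d=0$. Suppose that $q<M$ and that $K_q$ is such an orthant. Let $H$ be the extension of $V_q$ by reflection in the hyperplanes $y_1=0,\dots,y_d=0$. We claim that $H$ is perimeter minimizing in $\R^n$.

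Let $B=\{|y|<r\}$. Let $F$ have locally finite perimeter, be invariant under the same reflections, and agree with $H$ outside a compact subset of $B$. Modify $v^s$ in $K_q^s\cap B$, assigning the phase $q$ on $F$ and the phase $N$ off $F$. The phases below $q$ do not change, and by \eqref{eq:tension} the tension on their boundaries changes by at most $2\eta_sL_q$. Every other interface has tension within $\eta_sL_q$ of $L_q$ if it borders the phase $q$, and at most $2\eta_sL_q$ if it does not. Dividing the minimality inequality by $L_q$, we get, for almost every $r$,
\begin{equation}\label{eq:compare}
\begin{split}
\cH(\G_q^s\cap B)\le{}& P(F,B\cap\spt K_q^s)+\int_{\pa B\cap K^s_q}|\chi_F-\chi_{V_q^s}|\\
&+C\eta_s\big(r^{n-1}+P(F,B)\big).
\end{split}
\end{equation}
The last two terms tend to zero. By symmetry, $F$ and $H$ have no perimeter on the reflecting hyperplanes. Hence, by (b), the upper limit of the first term is at most $P(F,B\cap\overline{K_q})=2^{-d}P(F,B)$. Again by (b), $\G_q^s=\pa^*V_q^s$ on each compact subset of $K_q$ for large $s$. Lower semicontinuity gives
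\begin{equation}\label{eq:chain}
2^{-d}P(H,B)\le\liminf\cH(\G^s_q\cap B)\le\limsup\cH(\G^s_q\cap B)\le2^{-d}P(F,B).
\end{equation}
An arbitrary competitor can be made symmetric without increasing its perimeter: keep it in the one of the $2^d$ orthants where its perimeter in $B$ is least, and reflect. This proves the claim.

By Proposition \ref{prop:perimeter}, $H$ is empty, the whole space, or a half-space. In the last case its normal is orthogonal to $e_1,\dots,e_d$ by symmetry. Then $d<n$, and we can choose the remaining coordinates so that $H=\{y_{d+1}<0\}$. This completes the induction and proves (a).

Taking $F=H$ in \eqref{eq:chain} gives $\cH(\G_q^s\cap B)\to\cH(\G_q\cap B)$. If $K_q$ is empty, this follows from (b). Summing over $q$ we find $\sum_hP(V^s_h,B)\to\sum_hP(V_h,B)$ for arbitrarily large balls. By lower semicontinuity, the perimeter measure of each block then converges weakly. The limit measures give no mass to spheres, so (c) follows.
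\end{proof}

From now until the end of this section we assume (H2). We record what Proposition \ref{prop:limit} says about individual interfaces. Relabel the phases of the limit as $1,\dots,k+1$. By (b), no other phase of $v^s$ is present in a fixed ball for large $s$. For $i<j$ let
\[
\Sigma_{ij}=\overline{D_i}\cap\overline{D_j}=\{y_i=0\}\cap\overline{D_j}.
\]
This is a product of $n-1$ lines and half-lines, and it contains the origin. By (b), on bounded sets $\G^s_{ij}$ lies in a shrinking neighborhood of $\Sigma_{ij}$. Near a relative interior point of $\Sigma_{ij}$ only the phases $i$ and $j$ are present, so $\Om_i^s$ is perimeter minimizing there. Thus $\G^s_{ij}$ converges smoothly to $\Sigma_{ij}$ near such points. In particular,
\begin{equation}\label{eq:face}
\liminf_{s\to\infty}\cH(\G^s_{ij}\cap B_r(x))\ge cr^{n-1}\qquad\text{for }x\in\Sigma_{ij},\ r>0.
\end{equation}

\subsection{Decay of the excess}

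Let $B$ be a ball of radius $r$, and let $p$ be a realization of the phases present in $B$. Define
\[
\bn_{ij}=\frac{p_i-p_j}{\sigma_{ij}},\qquad X(B,p)=\sum_{i<j}\sigma_{ij}\int_{\G_{ij}\cap B}|\nu-\bn_{ij}|^2,\qquad \beta(B)=r^{1-n}\min_pX(B,p).
\]
If more than $n+1$ phases are present in $B$, set $\beta(B)=\infty$. The $\R^n$-valued map $U(x)=p_{v(x)}$ satisfies
\begin{equation}\label{eq:DU}
DU=-\sum_{i<j}\sigma_{ij}\,\bn_{ij}\otimes\nu\ \cH|_{\G_{ij}} .
\end{equation}

\begin{lemma}\label{lem:identities}
Let $v$ be minimizing in $B$, let $\zeta\in C_c^\infty(B)$ and let $d\in\R^n$. Then
\begin{gather}
\Big|\sum_{i<j}d\cdot(p_i-p_j)\int_{\G_{ij}}(\nu-\bn_{ij})\cdot\na\zeta\Big|\le2|d|\,\|\na\zeta\|_\infty X(B,p),\label{eq:div}\\
\sum_{i<j}\sigma_{ij}\int_{\G_{ij}}\bn_{ij}\wedge(\nu-\bn_{ij})\wedge\na\zeta=0.\label{eq:curl}
\end{gather}
\end{lemma}

\begin{proof}
The first variation of $E_0$ along $\zeta d$ vanishes:
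\[
\sum\sigma_{ij}\int_{\G_{ij}}\big[d\cdot\na\zeta-(d\cdot\nu)(\nu\cdot\na\zeta)\big]=0.
\]
Integration by parts gives $\int\pa_d\zeta\,\dv U=\int\na\zeta\cdot\pa_dU$. By \eqref{eq:DU} this reads
\[
\sum\sigma_{ij}\int_{\G_{ij}}\big[(d\cdot\na\zeta)(\bn_{ij}\cdot\nu)-(d\cdot\nu)(\bn_{ij}\cdot\na\zeta)\big]=0.
\]
Subtract the two identities. Then use $1-\bn_{ij}\cdot\nu=\frac12|\nu-\bn_{ij}|^2$ and $d\cdot\nu=d\cdot\bn_{ij}+d\cdot(\nu-\bn_{ij})$ to get \eqref{eq:div}. Identity \eqref{eq:curl} says that the exterior derivative of the one-form $U\cdot dx$ is closed.
\end{proof}

The next proposition is the main estimate. It has no smallness assumption on $v$.

\begin{proposition}\label{prop:decay}
Let $n\le7$. There are $\Lambda>1$ and $\eta_2>0$, depending only on $N$, such that if $\eta\le\eta_2$ and $v$ is minimizing in $B_\Lambda$, then
\[
\beta(B_1)\le\tfrac12\sup\{\beta(B):\ B\subset B_\Lambda\text{ a ball}\}.
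\]
\end{proposition}

\begin{proof}
Suppose not. Then there are $\eta_s\to0$, $\Lambda_s\to\infty$ and minimizers $v^s$ such that the suprema $F=F_s$ are positive and finite, and $\beta(B_1)>F/2$. Apply Proposition \ref{prop:limit}, pass to the coordinates $y$ of \eqref{eq:model}, and relabel the phases as above. The original ball $B_1$ becomes a fixed unit ball $B_*$, and $k\ge1$ because $\beta(B_*)>0$. We will find realizations $p'$ of $\{1,\dots,k+1\}$ such that
\begin{equation}\label{eq:goal}
X(B_R,p')=o(F)\qquad\text{for every fixed }R.
\end{equation}
This contradicts $\beta(B_*)>F/2$. We omit the index $s$ from now on.

\medskip
\noindent\textbf{Step 1. Choice of a reference simplex.}
With $\ell_i$ as in Lemma \ref{lem:simplex}, put
\[
\e_i=(F/\ell_i)^{1/2},\qquad i\le k .
\]
Then $\e_i/\e_j\to0$ for $i<j$. Along a subsequence there is $a\in\{0,\dots,k\}$ such that $\e_i\to0$ for $i\le a$, while $\e_i\ge c>0$ for $i>a$.

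For each ball $B$, let $\bn^B_{ij}$ be the normals of an optimal realization. If $B$ is fixed and has radius $r$, then for large $s$
\begin{equation}\label{eq:ball}
\int_{\G_{ij}\cap B}|\nu-\bn^B_{ij}|^2\le2\e_i^2r^{n-1}.
\end{equation}
Let $p$ be optimal for $\{|y|<1\}$, where all the phases $1,\dots,k+1$ are present. Write $p_{k+1}=0$ and $p_i=\ell_ib_i$. Let $\hat b_1,\dots,\hat b_k$ be the Gram--Schmidt orthonormalization of $b_1,\dots,b_k$, so that $b_i-\hat b_i\to0$. Since $b_i=\bn_{i,k+1}$, \eqref{eq:ball} and the smooth convergence of the interfaces give $b_i\to e_i$ for $i\le a$.

Rotate $v^s$ and $p$ together, by rotations tending to the identity, so that $\hat b_i=e_i$ for $i\le a$. This changes neither the limit nor the goal \eqref{eq:goal}. Then apply to $p$ alone an orthogonal map that fixes $e_1,\dots,e_a$ and sends $\hat b_j$ to $e_j$ for $a<j\le k$.

This last map changes each $\bn_{ij}$ by at most $C\e_i$. For $i>a$ that is trivial. For $i\le a$, note that the map fixes $p_1,\dots,p_a$ and $p_{k+1}$, and moves each other $p_j$ by at most $2\ell_j\le CF$. So it changes $\bn_{ij}$ by at most $CF/\ell_i=C\e_i^2$. We have arranged that
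\begin{equation}\label{eq:frame}
b_i\in\operatorname{span}(e_1,\dots,e_i),\quad b_i\to e_i,\quad \bn_{ij}\to e_i,\quad |\bn_{ij}-\bn^{B_1}_{ij}|\le C\e_i
\end{equation}
for all $i<j\le k+1$.

\medskip
\noindent\textbf{Step 2. Strong convergence of the tilt.}
On $\G_{ij}$ define
\[
g_{ij}=(\nu-\bn_{ij})/\e_i.
\]
Let $B'\subset B$ be fixed balls, with $B'$ centered on $\Sigma_{ij}$ and with ratio of radii at most $4$. By \eqref{eq:face} and \eqref{eq:ball}, $|\bn^B_{ij}-\bn^{B'}_{ij}|\le C\e_i$ for large $s$. Let $R\ge2$, $x\in\Sigma_{ij}\cap\overline{B_R}$ and $0<\rho\le R$. Join each of $B_\rho(x)$ and $B_1$ to $B_{2R}$ by a dyadic chain of balls. Together with \eqref{eq:frame}, this gives
\begin{equation}\label{eq:log}
\limsup_{s\to\infty}\int_{\G_{ij}\cap B_\rho(x)}\big(1+|g_{ij}|^2\big)\le C\rho^{n-1}\Big(\log R+\log\frac R\rho\Big)^2 .
\end{equation}
The relative boundary of $\Sigma_{ij}$ lies in finitely many $(n-2)$-planes. Inside a fixed ball, its $\rho$-neighborhood is covered by $O(\rho^{2-n})$ balls of radius $2\rho$ centered on it. By \eqref{eq:log}, this neighborhood contributes at most $O(\rho\log^2\rho)$ to $\limsup\int(1+|g_{ij}|^2)$. So nothing concentrates at the junctions.

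Now consider a relative interior point of $\Sigma_{ij}$. If $i>a$, then $g_{ij}\to0$ uniformly near it, since $\nu$ and $\bn_{ij}$ both tend to $e_i$. If $i\le a$, write $\G_{ij}$ locally as the graph of a function $\varphi$ over $\bn_{ij}^\perp$. It solves the minimal surface equation, $\na\varphi\to0$ smoothly, and $\|\na\varphi\|_{L^2}\le C\e_i$. Interior elliptic estimates bound $\na\varphi/\e_i$ in $C^1_{loc}$. Hence a subsequence of $g_{ij}$ converges locally uniformly. Its limit is orthogonal to $e_i$, because $\bn_{ij}\cdot g_{ij}=-\frac12\e_i|g_{ij}|^2$.

For fixed $i$, these limits fit together to a tangent vector field $g_i$ on
\[
\Sigma_i=\bigcup_{j>i}\Sigma_{ij}=\{y_i=0,\ y_1,\dots,y_{i-1}\ge0\},
\]
and $g_i=0$ for $i>a$. We have shown that
\begin{equation}\label{eq:strong}
\sum_{j>i}\int_{\G_{ij}}\Phi(y,g_{ij})\longrightarrow\int_{\Sigma_i}\Phi(y,g_i)
\end{equation}
for every continuous $\Phi$ with compact support in $y$ and $|\Phi(y,g)|\le C(1+|g|^2)$. By \eqref{eq:log},
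\begin{equation}\label{eq:growth}
\int_{\Sigma_i\cap B_R}|g_i|^2\le CR^{n-1}\log^2R\qquad(R\ge2).
\end{equation}

\medskip
\noindent\textbf{Step 3. Each $g_i$ is constant.}
Fix $i\le a$. In \eqref{eq:div} choose $d$ with $|d|\le2$, $d\cdot b_i=1$, and $d\cdot b_h=0$ for $h\neq i$. Only the interfaces of $\Om_i$ remain on the left. After division by $\ell_i\e_i$ we get
\[
\Big|\sum_{j>i}\int_{\G_{ij}}g_{ij}\cdot\na\zeta-\sum_{h<i}\frac{\e_h}{\e_i}\int_{\G_{hi}}g_{hi}\cdot\na\zeta\Big|\le C_\zeta\frac{F}{\ell_i\e_i}=C_\zeta\,\e_i .
\]
Since $\e_h/\e_i\to0$ and $\e_i\to0$, it follows that
\begin{equation}\label{eq:neumann}
\int_{\Sigma_i}g_i\cdot\na\zeta=0\qquad\text{for all }\zeta\in C_c^\infty(\R^n).
\end{equation}

Next take $\zeta$ supported in $\{y_1,\dots,y_{i-1}>0\}$. For large $s$, the phases below $i$ are absent near its support. Divide \eqref{eq:curl} by $\ell_i\e_i$. An interface $\G_{hj}$ with $i<h<j$ then carries a factor of order $\ell_h\e_h/(\ell_i\e_i)=(\ell_h/\ell_i)^{1/2}$, which tends to zero. Hence
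\[
\int_{\Sigma_i}e_i\wedge g_i\wedge\na\zeta=0 .
\]
So $g_i$ is curl free in the relative interior of the convex set $\Sigma_i$. Thus $g_i=\na w$, where $w\in H^1(\Sigma_i\cap B_R)$ for all $R$.

By \eqref{eq:neumann}, $w$ is harmonic with zero Neumann data. Its even extension in $y_1,\dots,y_{i-1}$ is harmonic on the hyperplane $\{y_i=0\}$, and by \eqref{eq:growth} its gradient is constant. Evenness then shows that
\begin{equation}\label{eq:constant}
g_i\text{ is a constant vector orthogonal to }e_1,\dots,e_i .
\end{equation}

\medskip
\noindent\textbf{Step 4. A better simplex.}
For $i\le a$ let
\[
Q_i=\exp\big(\e_i(g_i\otimes e_i-e_i\otimes g_i)\big),\qquad Q=Q_1Q_2\cdots Q_a,
\]
with $Q=\mathrm{Id}$ if $a=0$. These rotations tend to the identity. By \eqref{eq:frame} and \eqref{eq:constant}, $Q_i$ fixes $b_1,\dots,b_{i-1}$ \emph{exactly}. This is essential, since $\e_i$ is much larger than $\e_1,\dots,\e_{i-1}$. For $i\le a$ we obtain
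\[
Qb_i=Q_1\cdots Q_ib_i=b_i+\e_ig_i+o(\e_i).
\]
In addition, $|Qb_j-b_j|\le C\e_j$ for all $j\le k$. Since $\ell_j\e_j=o(\ell_i\e_i)$ for $i<j\le k$, and $p_{k+1}=0$, it follows that
\[
Q\bn_{ij}=\bn_{ij}+\e_ig_i+o(\e_i)\qquad\text{for }i\le a,\ i<j\le k+1.
\]
The same formula holds for $i>a$, because then $g_i=0$ and $\e_i\ge c$. Therefore
\[
\frac{X(B_R,Qp)}{F}=\sum_{i<j}\frac{\sigma_{ij}}{\ell_i}\int_{\G_{ij}\cap B_R}|g_{ij}-g_i+o(1)|^2\longrightarrow0
\]
by \eqref{eq:strong}. This is \eqref{eq:goal} with $p'=Qp$.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem \ref{thm:partition}]
Arguing by contradiction from Proposition \ref{prop:limit} and \eqref{eq:face}, we find $\Lambda_0>1$ and $c>0$ such that the following holds for small $\eta$. If $v$ is minimizing in $B_{\Lambda_0r}(x)$, then at most $n+1$ phases are present in $B_r(x)$, and
\begin{equation}\label{eq:face2}
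\cH(\G_{ij}\cap B_r(x))\ge cr^{n-1}\qquad\text{whenever }x\in\spt\Om_i\cap\spt\Om_j .
\end{equation}
Let $v$ be minimizing in $A$. For $\lambda\ge1$ put
\[
\omega(\lambda)=\sup\{\beta(B_r(x)):\ B_{\lambda r}(x)\subset A\}.
\]
By Lemma \ref{lem:density}, $\omega(\Lambda_0)\le CL_1$. Proposition \ref{prop:decay} and scaling give $\omega(\Lambda\lambda)\le\frac12\omega(\lambda)$. Hence there is $\gamma>0$ such that
\begin{equation}\label{eq:campanato}
\omega(\lambda)\le CL_1\lambda^{-2\gamma}\qquad(\lambda\ge\Lambda_0).
\end{equation}

(1) Let $A=\R^n$, and let $I$ be the set of all phases present. Then $|I|\le n+1$, and \eqref{eq:campanato} shows that $\beta$ vanishes on every ball. Realizations form a compact set modulo translations, so a single realization $p$ satisfies $X(B_R,p)=0$ for all $R$. By \eqref{eq:DU}, $DU$ is symmetric and nonpositive. Thus $U=\na\Psi$ for a concave function $\Psi$. Since $\na\Psi$ takes only the values $p_i$, we have
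\[
\Psi(x)=\min_{i\in I}\,(p_i\cdot x+t_i)
\]
for some constants $t_i$. The $p_i$ are affinely independent, so a translation makes all the $t_i$ equal. Then $v$ is given by \eqref{eq:standard}.

(2) Here constants may depend on $\sigma$ and on the distance to $\pa A$. Let $x\in\spt\Om_i\cap\spt\Om_j\cap A$. As in Step 2 above, \eqref{eq:face2} and \eqref{eq:campanato} give $|\bn_{ij}^{B_r(x)}-\bn_{ij}^{B}|\le Cr^\gamma$ for small $r$ and every ball $B\supset B_r(x)$ of radius at most $2r$. So $\bn^{B_r(x)}_{ij}$ converges to a unit vector $\bn_{ij}(x)$ at the rate $r^\gamma$. Taking $r=|x-x'|$ gives $|\bn_{ij}(x)-\bn_{ij}(x')|\le C|x-x'|^\gamma$. By Lebesgue differentiation, $\bn_{ij}(x)=\nu(x)$ almost everywhere on $\G_{ij}$.

Blow-ups at a point $x\in A$ exist by Lemma \ref{lem:density}. They are minimizing in $\R^n$, by cutting and pasting along spheres on which the traces converge. By the density estimate, their phases are exactly those with $x\in\spt\Om_i$, and each is present in every ball about the origin. By (1), a blow-up is thus a standard junction whose spine contains the origin. The interfaces converge smoothly away from the junctions, so its normals are the vectors $\bn_{ij}(x)$. These determine it uniquely.
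\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set of blow-downs of $u$ is nonempty, closed in $L^1_{loc}$ and invariant under dilations. By Lemma \ref{lem:limit} and Theorem \ref{thm:partition}, it consists of translates of standard junctions. Choose one whose set $I$ of phases has maximal cardinality. After dilating and passing to the limit, we may assume that its spine contains the origin. For a map $w$ put
\[
d_w(R)=\inf_{O\in O(n)}\|w(R\,\cdot)-u_I(O\,\cdot)\|_{L^1(B_1)}.
\]
Then $d_u$ is continuous and $\liminf_{R\to\infty}d_u(R)=0$.

Suppose that $\limsup_{R\to\infty}d_u(R)>\delta>0$. We may take $\delta$ so small that, for a partition $v$, the bound $d_v(r)\le\delta$ forces all phases of $I$ to be present in $B_r$. There are $R_s>R_s'\to\infty$ with $d_u(R_s')\to0$, $d_u\le\delta$ on $[R_s',R_s]$, and $d_u(R_s)=\delta$. Along a subsequence, $u(R_s\,\cdot)\to v$ and $R_s'/R_s\to\theta\in[0,1]$.

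Since $d_v(1)=\delta$ and $I$ is maximal, $v$ is a translate of a standard junction with phases $I$. If $\theta>0$, then $d_v(\theta)=0$. If $\theta=0$, then $d_v(r)\le\delta$ for all $r\le1$. In both cases every phase of $I$ is present in every ball about the origin. So the origin lies on the spine of $v$, and $d_v(1)=0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:curved}}\label{sec:curved}

Throughout this section $n=4$ and $\sigma$ satisfies (H3). Recall that $K=(0,\infty)^4$.

\subsection{The weakest interface}

\begin{lemma}\label{lem:clifford}
Let $A\subset K$ be perimeter minimizing in every ball compactly contained in $G=\{y\in\R^4: y_1>0,\ y_2>0\}$. Then $y_1y_2\le y_3y_4$ almost everywhere in $A$.
\end{lemma}

\begin{proof}
Introduce the coordinates
\[
\rho\cos\phi=\frac{y_1+y_2}{\sqrt2},\quad \rho\sin\phi=\frac{y_3+y_4}{\sqrt2},\quad \xi=\frac{y_1-y_2}{\sqrt2},\quad \tau=\frac{y_3-y_4}{\sqrt2}.
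\]
On $\overline K\setminus\{0\}$ we have $\rho>0$, $0\le\phi\le\frac\pi2$ and $\xi^2+\tau^2\le\rho^2$. Also
\[
2(y_1y_2-y_3y_4)=\rho^2\cos2\phi-(\xi^2-\tau^2).
\]
The function
\[
\Theta=\frac12\arccos\frac{\xi^2-\tau^2}{\rho^2}-\phi
\]
is continuous and $0$-homogeneous on $\overline K\setminus\{0\}$, where it has the sign of $y_1y_2-y_3y_4$. It is smooth, with nonzero gradient, on the open set $G'=\{\xi^2+\tau^2<\rho^2,\ |\phi|<\pi\}$. Every point of $\overline K$ with $\Theta>0$ lies in $G\cap G'$.

Suppose that $t:=\sup\{\Theta(y):y\in\spt A\setminus\{0\}\}$ is positive. The level set $S=G'\cap\{\Theta=t\}$ is a graph in $\phi$ over $\{\xi^2+\tau^2<\rho^2\}$, so it is connected. It is a rotated piece of the Clifford cone $\{y_1y_2=y_3y_4\}$, so it is minimal. It contains points with $\phi$ close to $-t$, so $S\not\subset\overline K$.

Choose $x_s\in\spt A$ with $\Theta(x_s)\to t$. Along a subsequence, $x_s/|x_s|\to x\in S\cap\overline K$. By Proposition \ref{prop:perimeter}, the sets $A/|x_s|$ subconverge in $G$ to a local minimizer $A'\subset K\cap\{\Theta\le t\}$ with $x\in\spt A'$. Every point of $S\cap\spt A'$ lies in $G$, and there the smooth minimal hypersurface $\pa A'$ touches $S$ from one side. By the strong maximum principle, $S\cap\spt A'$ is open in $S$. It is also closed in $S$ and nonempty. Hence $S\subset\spt A'\subset\overline K$, a contradiction.
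\end{proof}

\begin{proposition}\label{prop:vstar}
In Proposition \ref{prop:limit}, suppose that all five blocks of $v^s$ are present in $B_1$. Then $v$ is the image of $v_*$ under an isometry that takes the origin to a point $z$ with $|z|\le2$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:limit}(b), the support of each block of $v$ meets $\overline{B_1}$. So $k=4$ and $V_5=K$. Also $|y_i|\le1$ at the center of $B_1$ for each $i$, which gives $|z|\le2$.

We claim that $\Om_5$ satisfies the hypothesis of Lemma \ref{lem:clifford}. Let $B\Subset G$ be a ball, and let $F$ agree with $\Om_5$ outside a compact subset of $B$. Since $K$ is convex, replacing $F$ by $F\cap K$ does not increase $P(F,B)$. So we may assume $F\subset K$.

For large $s$ the phases $1$ and $2$ are absent near $\overline B$. By (H3),
\[
(1-\eta_s)L_5<\sigma_{i5}-\sigma_{i6}\le L_5=\sigma_{56}\qquad(i=3,4).
\]
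Thus, among partitions with the same blocks as $v^s$, the energy near $\overline B$ equals a constant plus $L_5$ times the perimeter of the phase $5$, up to an error $O(\eta_sL_5)$. In $V_5^s\cap B$, assign the phase $5$ on $F$ and the phase $6$ off $F$. If the radius of $B$ is chosen so that the traces converge, minimality gives
\begin{align*}
P(\Om_5^s,B)&\le P(F\cap V_5^s,B)+o(1)\\
&\le P(F,B)+P(V^s_5,B)-P(F\cup V_5^s,B)+o(1).
\end{align*}
Here $P(V_5^s,B)\to P(K,B)$ by Proposition \ref{prop:limit}(c), and $F\cup V_5^s\to K$ in measure. Lower semicontinuity yields $P(\Om_5,B)\le P(F,B)$, as claimed.

Therefore $\Om_5\subset\{y_1y_2\le y_3y_4\}$. Exchanging the roles of $(1,2,5)$ and $(3,4,6)$ in this last argument gives $\Om_6\subset\{y_1y_2\ge y_3y_4\}$. Since $\Om_5\cup\Om_6=K$, we have $v=v_*$ in the coordinates $y$.
\end{proof}

\subsection{Persistence of the junction}

The phases $1,2,3,4,6$ satisfy (H2). Take a realization $p_i=L_ib_i$, $p_6=0$, with $b_i=e_i+O(\eta)$. Let $v_0$ be its standard junction, which will serve as boundary datum.

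\begin{lemma}\label{lem:persist}
Given $\delta>0$, there is $\Lambda_1\ge7$ such that the following hold for all sufficiently small $\eta$.
\begin{enumerate}
\item Let $v$ be minimizing in $B_{\Lambda_1}$, with all five blocks present in $B_1$. Then for some $z\in B_3$ each of the six phases fills more than $\frac1{64}$ of $B_{1/2}(z)$.
\item Let $v$ be minimizing in $\R^4$, with all five blocks present in every ball about the origin. Then $v$ has properties \textup{(1)} and \textup{(2)} of Theorem \ref{thm:curved}.
\item Let $v$ be minimizing in $B_1$, with $v=v_0$ in $B_2\setminus B_1$ and $E_0(v,B_2)\le E_0(v_0,B_2)$. Then all five blocks are present in $B_{1/\Lambda_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each phase of $v_*$ fills at least $\frac1{32}$ of every ball about the origin. So (1) follows from Proposition \ref{prop:vstar} by contradiction. This fixes $\Lambda_1$.

For (2), take counterexamples with $\eta_s\to0$. The limit is $v_*(O\,\cdot)$, because the origin lies in the support of every block. Near the point $O^{-1}(1,1,1,1)$ only the phases $5$ and $6$ are present for large $s$. By Proposition \ref{prop:perimeter}, $\G^s_{56}$ converges smoothly there to the Clifford cone, whose second fundamental form does not vanish. So both properties hold for large $s$.

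For (3), again take counterexamples with $\eta_s\to0$. By Lemma \ref{lem:density}, $\cH(J_v\cap B_2)\le C$. Put $p_5=0$. For $i\le4$ and $j>i$, let $\tau_{ij}=|p_i-p_j|$ and $\bn_{ij}=(p_i-p_j)/\tau_{ij}$. As in \eqref{eq:DU}, the sum $\sum\tau_{ij}\int_{\G_{ij}\cap B_2}\bn_{ij}\cdot\nu$ is the integral of a divergence. It depends only on the boundary values, so it equals $E_0(v_0,B_2)$. Since $\tau_{ij}\le\sigma_{ij}+L_5$, we get
\[
\frac12\sum_{i\le4,\ j>i}\tau_{ij}\int_{\G_{ij}\cap B_2}|\nu-\bn_{ij}|^2\le E_0(v,B_2)-E_0(v_0,B_2)+CL_5\le CL_5 .
\]
Now $L_5/\tau_{ij}\to0$ and $\bn_{ij}\to e_i$. Hence $\int_{\G_{ij}\cap B_2}|\nu-e_i|\to0$ for $i\le4$.

Along a subsequence the blocks converge to sets $V_1,\dots,V_5$. In $B_2\setminus B_1$ these agree with $D_1,\dots,D_5$. In $B_2$ they satisfy
\[
\pa_4\chi_{V_h}=0\quad(h\le3),\qquad \pa_1\chi_{V_h}\ge0\quad(h=4,5).
\]
The first relation gives $V_h=D_h$ for $h\le3$. The second, applied along lines parallel to $e_1$, gives $V_4\subset\{y_4<0\}$ and $V_5\subset\{y_4>0\}$. Thus $V_h=D_h$ for all $h$, and all blocks are present in $B_{1/\Lambda_1}$ for large $s$.
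\end{proof}

\subsection{Construction of the entire solution}

Fix $\eta$ as in Lemma \ref{lem:persist}, and let $W$ satisfy (H1) and (H3). Put $d_0=\frac13\min_{i\ne j}|a_i-a_j|$. Call a pair $(x,r)$ \emph{good} for $u$ if
\begin{itemize}
\item $u$ is minimizing for $E_1$ in $B_{\Lambda_1r}(x)$, and $|u|\le M_0$ there;
\item each of the six sets $\{|u-a_i|\le d_0\}$ fills at least $\frac1{64}$ of $B_r(x)$.
\end{itemize}

We claim that there is $r_0=r_0(W)$ such that
\begin{equation}\label{eq:halve}
(x,r)\text{ good},\ r\ge r_0\quad\Longrightarrow\quad (x',r/2)\text{ is good for some }x'\in B_{3r}(x).
\end{equation}
Otherwise there are counterexamples with $r_s\to\infty$. By Lemma \ref{lem:limit}, the maps $u_s(x_s+r_s\,\cdot)$ subconverge to a minimizing partition of $B_{\Lambda_1}$ with all phases present in $B_1$. Let $z$ be given by Lemma \ref{lem:persist}(1). Since $B_{\Lambda_1/2}(z)\subset B_{\Lambda_1}$, the pair $(x_s+r_sz,r_s/2)$ is good for large $s$. This proves \eqref{eq:halve}.

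Next we produce good pairs with arbitrarily large radius. Let $w_s$ be a recovery sequence for $v_0$ in $B_2$, with $|w_s|\le M_0$. Let $\tilde u_s$ minimize $E_{\e_s}(\cdot,B_2)$ among the maps that equal $w_s$ outside $B_1$. By truncation we may take $|\tilde u_s|\le M_0$. By Proposition \ref{prop:gamma} and Lemma \ref{lem:limit}, a subsequence converges to a partition as in Lemma \ref{lem:persist}(3). Apply Lemma \ref{lem:persist}(1) to this partition at the scale $1/\Lambda_1$. It follows that, for large $s$, the map $u_s=\tilde u_s(\e_s\,\cdot)$ has a good pair of radius $r_s=(2\Lambda_1\e_s)^{-1}$.

Iterate \eqref{eq:halve} until the radius drops below $r_0$, and translate the last center to the origin. Every pair $(x,r)$ in the resulting chain satisfies $|x|\le6r$. In particular $u_s$ is minimizing in $B_{r_s}$. For each $R\in[r_0,r_s]$ the chain contains a radius in $(R/2,R]$. Hence
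\begin{equation}\label{eq:allscales}
\big|\{|u_s-a_i|\le d_0\}\cap B_{7R}\big|\ge\tfrac1{64}|B_{R/2}|,\qquad i=1,\dots,6 .
\end{equation}
By elliptic estimates, a subsequence of $u_s$ converges in $C^1_{loc}(\R^4)$ to a bounded entire minimizing solution $u$. It satisfies \eqref{eq:allscales} for all $R\ge r_0$. So every blow-down of $u$ is a minimizing partition with all six phases present in every ball about the origin. Lemma \ref{lem:persist}(2) now gives Theorem \ref{thm:curved}. \qed

\end{document}
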